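\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\sh}[1]{\par\medskip\noindent\textbf{#1}\quad}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\mf}{\mathfrak}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\bracket}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Functorial sl(N) link homology for all colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite-dimensional homology theory for framed links colored by arbitrary irreducible representations of $\mf{sl}(N)$, functorial for framed cobordisms. This proves Khovanov's categorification conjecture in type A, with rational coefficients.
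\end{abstract}

\maketitle

\section{Introduction}

A simple Lie algebra $\mf g$ gives a polynomial invariant $\bracket L$ of framed oriented links whose components are colored by irreducible representations of $\mf g$ \cite{RT}. Khovanov opened his paper on $\mf{sl}(3)$ homology \cite{Kh1} with the conjecture that, for simply-laced $\mf g$, this polynomial comes from a bigraded homology theory with three properties.
\begin{enumerate}
\item[(i)] Its Euler characteristic is $\bracket L$.
\item[(ii)] It is a functor, at least up to sign, on colored framed cobordisms.
\item[(iii)] On the unknot it gives a commutative Frobenius algebra whose graded dimension is the quantum dimension of the color.
\end{enumerate}

For $\mf{sl}(N)$ all three are known when the colors are exterior powers of the defining representation $V$. The groups are due to Khovanov and Rozansky \cite{KR}, Wu \cite{Wu} and Yonezawa \cite{Yo}. Strict functoriality is due to Ehrig, Tubbenhauer and Wedrich \cite{ETW}.

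For other colors there are two kinds of theories with property (i). Those of Webster \cite{We}, who treats every $\mf g$, and of \cite{CK,FSS,Ca} in general assign an infinite-dimensional space to the unknot, which excludes (iii). Finite-dimensional groups were defined by Khovanov for $\mf{sl}(2)$ \cite{Kh2} and by Robert and Wagner for symmetric powers \cite{RW2}. Gorsky and Wedrich \cite{GW}, extending \cite{GLW}, defined them for every color of $\mf{sl}(N)$. Here the difficulty is (ii). For $N=2$, Beliakova and Wehrli studied cobordism maps \cite{BW}, and Qi, Robert, Sussan and Wagner \cite{QRSW} recently gave a functorial colored theory in characteristic $p$, which categorifies the invariant at a root of unity. Functoriality for non-minuscule colors is listed as an open problem in \cite{KS}. To our knowledge, (i)--(iii) have not been obtained for all colors of any simple Lie algebra. We obtain them for $\mf{sl}(N)$.

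Let $\lambda$ be a partition of $n$. The representation $V_\lambda$ is cut out of $V^{\otimes n}$ by an idempotent $e\in\Q[S_n]$. As in \cite{GW}, we replace each component of a link by $n$ parallel copies and take the image of $e$ in the homology of this cable. A framed cobordism can be cabled too, but the resulting maps are the wrong ones. The cabled unknot has homology $\Q[x_1,\dots,x_n]/(x_i^N)$. The cabled disc gives the element $1$ of this ring, which $e$ kills unless $\lambda$ has one row. The cabled torus evaluates to $N^n$, whereas we need $\dim V_\lambda$.

We correct the maps by decorating the surface. A \emph{net} on $\Sigma$ is a diagram of Soergel bimodules drawn on $\Sigma$. It records where the parallel sheets of the cable are stuck together into a foam. Nets modulo local relations form a module $Z(\Sigma)$ which depends only on the abstract surface, and each of its elements gives a map for every framed embedding of $\Sigma$. To get a functor we need elements $z_\Sigma\in Z(\Sigma)$ that are invariant under diffeomorphisms, are compatible with gluing, and equal $e$ on the annulus.

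Two facts, proved in Section~\ref{nets}, turn this into a question of algebra. First, the mapping class group of a surface with boundary acts trivially on $Z(\Sigma)$. Second, nets on a disc with holes are exactly the operations on the equivariant homology of the cabled unknot that are multilinear over symmetric polynomials. It remains to find a Frobenius product with this linearity on the image of $e$. One is supplied by the Gaudin model: a theorem of Mukhin, Tarasov and Varchenko \cite{MTV2} implies that this image is a cyclic module over the Bethe algebra.

Put $\ell_\lambda=\sum_i\lambda_i(N+1-2i)$. In Sections~\ref{chains} and \ref{invariance} we prove

\begin{theorem}\label{main}
For every $N\ge2$ there is a functor $\cH$ from the category of framed oriented links in $\R^3$ and framed oriented cobordisms, with components colored by irreducible representations of $\mf{sl}(N)$, to finite-dimensional bigraded $\Q$-vector spaces. It has the following properties.
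\begin{enumerate}
\item $\sum_{i,j}(-1)^iq^j\dim\cH^{i,j}(L)=\bracket L$.
\item Split unions go to tensor products. A cobordism with components $\Sigma_k$ of colors $\lambda^{k}$ induces a map of bidegree $(0,-\sum_k\ell_{\lambda^k}\chi(\Sigma_k))$.
\item The homology of the $0$-framed unknot colored by $V_\lambda$ is a commutative Frobenius algebra in homological degree $0$, of graded dimension $\dim_qV_\lambda$. For $\ext^kV$ it is the cohomology ring of the Grassmannian $\mathrm{Gr}(k,N)$.
\item On links and cobordisms colored by $V$, it is the Khovanov--Rozansky functor.
\end{enumerate}
\end{theorem}

There is no sign ambiguity. The functor comes from an equivariant one, $\cH_R$, defined over $R=\Q[t_1,\dots,t_N]$.

\begin{corollary}\label{lasagna}
For each color, $\cH$ and $\cH_R$ extend to links in $S^3$ and cobordisms in $S^3\times[0,1]$, and define skein lasagna modules of smooth oriented $4$-manifolds.
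\end{corollary}

The maps remain nontrivial in every genus. Let $K$ be the fraction field of $R$.

\begin{prop}\label{nonvanishing}
For a knot $J$ colored by $V_\lambda$, the space $\cH_R(J)\otimes K$ has dimension $\dim V_\lambda$. Every connected framed cobordism between knots induces an isomorphism of these spaces.
\end{prop}

This gives a slice genus bound for each weight of each representation, see Section~\ref{last}.

Two parts of Khovanov's conjecture are not covered. We do not treat types D and E, and we work over $\Q$. The second restriction is inherent in our construction: the algebra we get for the adjoint representation of $\mf{sl}(3)$ has no graded Frobenius form over $\Z$.

Several ideas are borrowed. Nets are string nets for a pivotal bicategory, as in \cite{FSY}. Current algebras entered the study of annular foams in \cite{BGHL,QR2}. The filtration argument in Theorem~\ref{planar} is patterned on Ginzburg's \cite{Gi}. Testing identities of chain maps after a generic deformation is the method of \cite{Bl,ETW}. Hausel's big algebras \cite{Ha} suggested that the unknot should be a Bethe algebra. Finally, Theorem~\ref{maps} is a case of the functoriality for foams in four-space discussed in \cite{GW}; for $N=2$ see \cite{RSWWZ}. We prove the case we need directly.

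\section{Cables and the colored sl(N) invariant}\label{cables}

A color is a partition $\lambda$ with fewer than $N$ rows. A framing is a nowhere zero normal vector field. Cobordisms lie in $\R^3\times[0,1]$ and are taken up to framed isotopy rel boundary. We restrict to links given by diagrams with the blackboard framing; they form an equivalent subcategory. The \emph{cable} $\wt D$ of a diagram, or $\wt\Sigma$ of a cobordism, has $n=|\lambda|$ parallel and equally oriented copies of each component of color $\lambda$. In particular, components of trivial color are erased.

Normalize the uncolored $\mf{sl}(N)$ polynomial so that it is invariant under all Reidemeister moves and equals $[N]$ on the unknot. We define $\bracket L$ as its value on $\wt D$ with a primitive Hecke idempotent for $V_\lambda$ inserted into each cabled component. This is the invariant of \cite{RT}, up to the usual monomial determined by framings and linking numbers.

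\sh{Notation}
Let $p(u)=\prod_{j=1}^N(u-t_j)$, and for a given $n$ let
\[
P=R[x_1,\dots,x_n],\qquad \Lambda=P^{S_n},\qquad M=P/(p(x_1),\dots,p(x_n)).
\]
All variables have degree $2$. Evaluation at $x_i=t_{c_i}$ identifies $M\otimes K$ with the functions on words $c\in\{1,\dots,N\}^n$. Hence $M\otimes K=\bigoplus_\mu M_\mu$, where $M_\mu$ consists of the functions supported on words of content $\mu$. The ring $\Lambda$ acts on these summands by distinct characters. The trace
\begin{equation}\label{trace}
\varepsilon(f)=\pm\sum_c\frac{f(t_{c_1},\dots,t_{c_n})}{p'(t_{c_1})\cdots p'(t_{c_n})}
\end{equation}
gives a perfect $S_n$-invariant pairing $(u,v)=\varepsilon(uv)$ on $M$, with values in $R$. The overall sign is a matter of convention in (A) below.

Let $B_i=P\otimes_{P^{s_i}}P$. Let $F_i$ be the Rouquier complex $B_i\to P$, with $P$ in homological degree $0$. We suppress shifts of the internal grading.

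\sh{Uncolored homology}
We use three facts.

\smallskip
(A) \cite{RW1,ETW}. The $\mf{gl}(N)$ webs in a disc, and the foams between them modulo isotopy and local relations, form graded $R$-linear categories whose morphism spaces are free $R$-modules. We pass to their additive Karoubi envelopes. A dot $x$ on a facet of thickness one satisfies $p(x)=0$. The state space of $n$ concentric circles is $M$, shifted down by $n(N-1)$, with a polynomial $f$ represented by dotted cups. Nested spheres dotted by $f$ evaluate to $\varepsilon(f)$.

\smallskip
(B) \cite[Section 4]{ETW}. A tangle diagram $\tau$ has a bounded complex of webs $\br\tau$. An oriented tangle cobordism induces a homotopy class of chain maps, which depends only on its isotopy class rel boundary. These assignments respect composition and planar gluing, and Morse moves give the cup, cap and saddle foams. We put oriented resolutions in homological degree $0$ and give the Reidemeister maps degree $0$. For a link, state spaces turn $\br\tau$ into a complex of free $R$-modules whose Euler characteristic is the $\mf{sl}(N)$ polynomial. A link cobordism has bidegree $(0,-(N-1)\chi)$.

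\smallskip
(C) \cite{MV,QR1,RW2}, see also \cite{KRW}. There are graded monoidal functors from Soergel bimodules over $P$ to webs and foams on $n$ upward strands, compatible with adding parallel strands. They send $x_i$ to a dot on the $i$-th sheet, $B_i$ to the web in which strands $i$ and $i+1$ merge and split, and the Rouquier complex of a braid $\beta$ to a shift of $\br\beta$.

\section{Nets}\label{nets}

Fix $n\ge1$ throughout this section.

\subsection{Soergel bimodules}

Order the partitions of $n$ lexicographically. A partition $a$ divides the variables into consecutive blocks of sizes $a_1,a_2,\dots$. Let $S_a$ be its Young subgroup, $P^a$ the ring of invariants, $e_a\in\Q[S_a]$ the antisymmetrizing idempotent, and $\Delta_a$ the product of the Vandermonde determinants of the blocks. The extension $P^a\subset P$ is Frobenius, with trace
\[
\partial_a(f)=|S_a|\,e_a(f)/\Delta_a .
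\]
Dual homogeneous bases $y_i,y_i^*$ satisfy $\sum y_iy_i^*=\Delta_a$.

Singular Soergel bimodules form a $2$-category. Its objects are the rings $P^a$. Its $1$-morphisms are generated by induction and restriction between $P^a$ and $P$ under tensor products, sums, shifts and summands, and its $2$-morphisms are all bimodule maps. The traces $\partial_a$ make it pivotal, since both adjoints of $X$ are identified with $\Hom_\Lambda(X,\Lambda)$. The $(P,P)$-bimodules in it are the ordinary Soergel bimodules. All of this is obtained by base change from $\Q[x_1,\dots,x_n]$.

\begin{prop}\label{cells}
Every singular Soergel $(P^a,P^a)$-bimodule $X$ is a summand of a direct sum of copies of $P^a$ and of bimodules $Y\otimes_{P^b}Y'$ with $b>a$.
\end{prop}

\begin{proof}
Let $w_a$ be the longest element of $S_a$. The corresponding indecomposable Soergel bimodule is $B_a=P\otimes_{P^a}P$. Now $X$ is a summand of the restriction of $X'=P\otimes_{P^a}X\otimes_{P^a}P$, and $X'$ is a summand of both $B_a\otimes X'$ and $X'\otimes B_a$. Indecomposable bimodules categorify the Kazhdan--Lusztig basis \cite{So}. So for each indecomposable summand $B_w$ of $X'$ we have $w\le_Lw_a$ and $w\le_Rw_a$.

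We use the description of cells in $S_n$, see \cite{Ge}. If $w$ lies in the two-sided cell of $w_a$, then it lies in the same left cell and the same right cell, so $w=w_a$. The restriction of $B_a$ is a sum of copies of $P^a$. Otherwise the two-sided cell of $w$ contains $w_b$ for some $b$ strictly dominating $a$. Then $b>a$, and $B_w$ is a summand of $Y\otimes B_b\otimes Y'$ for some $Y,Y'$.
\end{proof}

\subsection{Nets on surfaces}

\sh{Definition}
A \emph{net} on a compact oriented surface $\Sigma$ is a string diagram for this $2$-category drawn on $\Sigma$. Its regions are labelled by partitions of $n$, its edges by bimodules and its vertices by bimodule maps. A region labelled $(1^n)$ is \emph{thin}, and a net is thin if all its regions are. Regions that meet $\partial\Sigma$ must be thin. Unless we say otherwise, edges do not meet $\partial\Sigma$.

Let $Z(\Sigma)$ be the graded $R$-module spanned by thin nets, modulo isotopy, the linear relations that hold inside discs, and the vanishing of any net with $p(x_i)$ in one of its regions.

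\medskip
The Frobenius structure gives three local rules. A thin disc containing $f$, inside a region $a$, equals $\partial_a(f)$. A disc labelled $a$ containing $f$, inside a thin region, equals $f\Delta_a$. A thin strip between two regions labelled $a$ may be cut across, if we put $y_i$ and $y_i^*$ into the two ends and sum over $i$.

\begin{prop}\label{thin}
Every net determines an element of $Z(\Sigma)$. This assignment respects isotopy, local relations and gluing, and takes a thin net to its own class. The same holds for nets with prescribed edges ending on $\partial\Sigma$.
\end{prop}

\begin{proof}
Choose $u_a\in P$ homogeneous with $\partial_a(u_a)=1$. Take a cell decomposition of $\Sigma$ transverse to the net. Around each $0$-cell lying in a region $a$, insert a small thin disc containing $u_a$. Every $1$-cell now runs between thin regions, so the edges crossing it multiply to a Soergel bimodule. Every $2$-cell evaluates to a map of Soergel bimodules. Thus the dual graph is a thin net.

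Dividing a $2$-cell by a new $1$-cell changes this thin net by a local relation. So does dividing a $1$-cell by a new $0$-cell: the two halves of the new disc enter adjacent vertices of the dual graph, and their composite is the identity. Any two decompositions are related by these subdivisions and their inverses, so the class is well defined. To check an isotopy or a relation supported in a disc, choose a decomposition having that disc inside a $2$-cell. The other claims follow from the construction.
\end{proof}

\sh{Discs and spheres}
The functor in (C) is pivotal. Indeed, $B_i$ and its web each have a single cap that serves for both left and right duality. The two caps agree up to a nonzero scalar, because the degree zero endomorphisms of the web are scalars. A thin net on $\Sigma$ therefore gives a linear combination of foams in $\Sigma\times[0,1]$, compatibly with isotopy and with the relations of $Z(\Sigma)$. The empty net gives $n$ parallel sheets.

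A net on a disc evaluates to a polynomial, so $Z(\mathrm{disc})$ is a quotient of $M$. Passing to foams and using (A), we get $Z(\mathrm{disc})=M$. In the same way we get a functional $Z(S^2)\to R$ which sends a polynomial $f$ to $\varepsilon(f)$.

\sh{Annuli}
Cutting along a radius identifies thin nets on the annulus, modulo isotopy and relations in discs, with the trace of the category of Soergel bimodules. By Elias and Lauda \cite[Theorem 3.2]{EL}, this trace is the algebra
\[
\HH=P\rtimes S_n .
\]
We choose signs so that the core circle labelled $B_i$ is $1-s_i$. Putting an annulus around a disc then gives the standard faithful action of $\HH$ on $P$. More generally, $\HH$ acts on $Z(\Sigma)$ at each boundary circle. Turning the annulus over gives the anti-involution $h\mapsto h^\dagger$ that fixes all $x_i$ and $s_i$.

Let $\iota_a$ be the annulus divided by its core circle into an incoming region $a$ and an outgoing thin region. Let $\rho_a$ be the same annulus turned over. Then
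\begin{equation}\label{annuli}
\rho_a\iota_a=|S_a|,\qquad \iota_a\rho_a=|S_a|\,e_a .
\end{equation}
For the first equality, cut the thin annulus to get $\partial_a(\sum y_iy_i^*)=|S_a|$. For the second, note that the left side acts on $P$ by $f\mapsto\Delta_a\partial_a(f)$.

\subsection{A spanning set}

Let $a'$ be the conjugate partition, and put $d_a=n!/\prod_ia'_i!$. Let $p_j(u)$ be the product of $u-x_i$ over the $j$-th block of $a$, and let $p_0=p$. Define $E_a$ as the quotient of $P^a$ by the relations
\[
p_{j+1}\text{ divides }p_j,\qquad j\ge0 .
\]
It is zero if $a_1>N$. Otherwise it is the equivariant cohomology ring of a partial flag variety. It is then free over $R$, and $E_a\otimes K$ is a product of copies of $K$, one for each chain $\{1,\dots,N\}\supseteq I_1\supseteq I_2\supseteq\cdots$ with $|I_j|=a_j$. At such a chain $\Lambda$ acts as it does on $M_\mu$, where $\mu_i=\#\{j: i\in I_j\}$. These $\mu$ are the rearrangements of $a'$, padded with zeros, and $\dim M_\mu=d_a$. Counting words by their content gives
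\begin{equation}\label{count}
\sum_a d_a\operatorname{rk}E_a=N^n .
\end{equation}

\begin{prop}\label{weyl}
The right $P^a$-module $W_a=\HH e_a\big/\sum_{b>a}\HH e_b\HH e_a$ is generated by $d_a$ homogeneous elements. The relations $p_{j+1}\mid p_j$ for $j\ge1$ hold on it.
\end{prop}

\begin{proof}
We may omit the variables $t_j$. Let $m=n+1$ and
\[
U=\big((\Q^m)^{\otimes n}\otimes\mathrm{sgn}\otimes W_a\big)^{S_n}.
\]
The current algebra $\mf{gl}_m[z]$ acts on $U$, with $g\otimes z^r$ acting by $\sum_ig^{(i)}x_i^r$. A weight space whose weight rearranges to $b$ is isomorphic to $e_bW_a$, so it vanishes for $b>a$. Hence $e_a$ gives a vector $v$ of weight $a$ which is killed by the positive root currents. By Schur--Weyl duality the enveloping algebra maps onto $(\End(\Q^m)[z]^{\otimes n})^{S_n}$, whose weight blocks act through the spaces $e_b\HH e_a$. So $v$ generates $U$.

The element $E_{jj}\otimes z^r$ acts on $v$ as right multiplication by the $r$-th power sum of the $j$-th block, and the $m$-th block is empty. Thus $U$ is a quotient of the global Weyl module of $\mf{sl}_m[z]$ with highest weight $a$.

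Two properties of Weyl modules finish the proof. On the highest weight vector, the series $\exp\big(-\sum_{r\ge1}((E_{jj}-E_{j+1,j+1})\otimes z^r)u^r/r\big)$ is a polynomial of degree at most $a_j-a_{j+1}$ \cite{CP}. This says that $p_{j+1}$ divides $p_j$. Next, the local Weyl module has the character of $\bigotimes_i\ext^{a'_i}\Q^m$ \cite{CL}. Its weight space of weight $(1^n,0)$ has dimension $d_a$, and it maps onto the quotient of $W_a$ by the positive degree part of $P^a$. Apply the graded Nakayama lemma.
\end{proof}

For each $a$ fix lifts $h_1,\dots,h_d\in\HH e_a$ of these generators, where $d=d_a$. Let $\Sigma$ be connected, with $k\ge1$ boundary circles. Denote by $\Sigma_a$ the net which is $\iota_a$ near each boundary circle and has a single region $a$ elsewhere. Let $Z_{\ge a}$ and $Z_{>a}$ be the submodules of $Z(\Sigma)$ spanned by nets having a region $b\ge a$, respectively $b>a$. They filter $Z(\Sigma)$.

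\begin{prop}\label{span}
There is a surjection $E_a^{\,d^k}\to Z_{\ge a}/Z_{>a}$ given by
\[
(f_{i_1\dots i_k})\longmapsto\sum\,(h_{i_1}f_{i_1\dots i_k}\otimes h_{i_2}\otimes\dots\otimes h_{i_k})\,\Sigma_a .
\]
\end{prop}

\begin{proof}
Choose disjoint arcs that cut $\Sigma$ into a disc. Given a net with a region $a$, expand a small disc in that region until it fills everything except a collar of $\partial\Sigma$ and narrow bands around the arcs. Move all vertices into the collar. Each band then carries the identity map of a $(P^a,P^a)$-bimodule.

By Proposition~\ref{cells}, this identity is a sum of maps of two kinds. Those that factor through $Y\otimes_{P^b}Y'$ give nets in $Z_{>a}$. Those that factor through $P^a$ cut the band, and its two halves retract into the collar. So modulo $Z_{>a}$ we may assume that the net lies in the collar and that the rest of $\Sigma$ is labelled $a$. Inserting $\rho_a\iota_a/|S_a|$ at the inner edge of each collar writes the net as an element of $\HH^{\otimes k}$ applied to $\Sigma_a$.

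By (\ref{annuli}), at any boundary circle $e_a$ fixes $\Sigma_a$, and $e_b$ creates a region $b$. A polynomial in $P^a$ passes from one boundary circle to another through the region $a$. Hence $Z_{\ge a}/Z_{>a}$ is a quotient of the $k$-th tensor power of $W_a$ over $P^a$.

By Proposition~\ref{weyl}, it remains to check that $p_1\mid p$ holds in a region $a$. Let $\sum_{l<a_1}r_lu^l$ be the remainder of $p$ modulo $p_1$, so that $p(x_1)=\sum r_lx_1^l$. These powers of $x_1$ belong to a basis of $P$ over $P^a$. So $r_l=\partial_a(p(x_1)g_l)$ for some $g_l\in P$. This is a thin disc containing $p(x_1)$, and it vanishes.
\end{proof}

\begin{corollary}\label{mcg}
If $\Sigma$ is connected and has boundary, every diffeomorphism of $\Sigma$ that is the identity near $\partial\Sigma$ acts trivially on $Z(\Sigma)$.
\end{corollary}

\begin{proof}
It fixes each of the spanning nets, once they are drawn in a small enough collar.
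\end{proof}

\subsection{Discs with holes}

Let $\Sigma$ be a disc with $r\ge0$ holes. Filling the holes by elements of $M=Z(\mathrm{disc})$ turns $z\in Z(\Sigma)$ into a map $\ev(z):M^{\times r}\to M$. This map is $\Lambda$-multilinear, since symmetric polynomials pass through all edges.

\begin{theorem}\label{planar}
The map $\ev$ is a graded isomorphism from $Z(\Sigma)$ to the module of $\Lambda$-multilinear maps $M^{\times r}\to M$.
\end{theorem}

\begin{proof}
\emph{Step 1.} For $r=0$, Proposition~\ref{span} and (\ref{count}) give $N^n$ generators of the free $R$-module $M$ of rank $N^n$. They must form a basis. So we have isomorphisms
\begin{equation}\label{grM}
E_a^{\,d}\cong M_{\ge a}/M_{>a},\qquad (f_i)\mapsto\sum h_i(f_i\Delta_a).
\end{equation}
Assume that $E_a\neq0$. If $f\in P^a$ and $f\Delta_a\in M_{>a}$, then $h_1(f\Delta_a)\in M_{>a}$, so $f=0$ in $E_a$. Since $\Delta_a\partial_a=|S_a|e_a$, it follows that $\partial_a$ induces a map $M\to E_a$ which kills $M_{>a}$. Define $\Lambda$-linear maps
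\[
\psi_i:M\to E_a,\qquad \psi_i(v)=\partial_a(h_i^\dagger v).
\]
For any $h\in\HH$, the map $v\mapsto\partial_a(h^\dagger v)$ is an $E_a$-linear combination of the $\psi_i$. This is because the $h_i$ generate $W_a$, and $\HH e_bM\subset M_{>a}$ for $b>a$.

\smallskip
\emph{Step 2.} We claim that $\psi=(\psi_i):E_a\otimes_\Lambda M\to E_a^{\,d}$ is onto. By Nakayama's lemma it suffices to show that the $\psi_i$ are independent modulo the positive degree part of $E_a$. By Step 1 they then span all the functionals $f\mapsto\partial_a(h^\dagger f)(0)$ on $\Q[x_1,\dots,x_n]$. Up to a nonzero factor, $\partial_a(f)(0)$ is the value at $0$ of $\Delta_a(\partial/\partial x)f$. So we need $\dim\mathcal D_a\ge d_a$, where $\mathcal D_a$ is spanned by all derivatives of all permutations of $\Delta_a$.

This inequality is due to Bergeron and Garsia \cite{BG}, and has a short inductive proof. For $1\le i\le a_1$ let $j=a_i'$, and let $a^{(i)}$ be the partition obtained by lowering $a_j$ by one. Permute $\Delta_a$ so that $x_n$ lies in the $j$-th block, and differentiate $a_j-i$ times in $x_n$. The result has degree $i-1$ in $x_n$, and its leading coefficient is a nonzero multiple of a permutation of $\Delta_{a^{(i)}}$. So, when $\mathcal D_a$ is filtered by degree in $x_n$, the graded piece of degree $i-1$ contains $\mathcal D_{a^{(i)}}$. Therefore
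\[
\dim\mathcal D_a\ge\sum_id_{a^{(i)}}=\sum_id_a\,a_i'/n=d_a .
\]

\smallskip
\emph{Step 3.} Over each factor $K$ of $E_a\otimes K$, the source of $\psi$ becomes some $M_\mu$ of dimension $d$. So the kernel of $\psi$ is $R$-torsion. A $\Lambda$-multilinear map $M^{\times r}\to E_a$ extends to an $E_a$-multilinear map on $E_a\otimes_\Lambda M$, and this extension kills torsion. Hence the map is uniquely of the form
\[
(v_1,\dots,v_r)\mapsto\sum f_{i_1\dots i_r}\psi_{i_1}(v_1)\cdots\psi_{i_r}(v_r),\qquad f_{i_1\dots i_r}\in E_a .
\]

\smallskip
\emph{Step 4.} Let $Y_{\ge a}$ and $Y_{>a}$ consist of the $\Lambda$-multilinear maps with values in $M_{\ge a}$ and $M_{>a}$. By (\ref{grM}) and Step 3, $Y_{\ge a}/Y_{>a}$ embeds in $E_a^{\,d^{r+1}}$. Consider
\[
E_a^{\,d^{r+1}}\twoheadrightarrow Z_{\ge a}/Z_{>a}\xrightarrow{\ \ev\ }Y_{\ge a}/Y_{>a}\hookrightarrow E_a^{\,d^{r+1}} .
\]
By the local rules, $(h_{i_0}f\otimes h_{i_1}\otimes\dots\otimes h_{i_r})\Sigma_a$ evaluates to
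\[
(v_1,\dots,v_r)\mapsto h_{i_0}\Big(f\Delta_a\prod_{j=1}^r\partial_a(h_{i_j}^\dagger v_j)\Big).
\]
So the composite is the identity, and all three maps are bijective. If $E_a=0$, both middle terms vanish. Thus $\ev$ is bijective on every graded piece of a finite filtration.
\end{proof}

\subsection{A (1+1)-dimensional TQFT with values in nets}\label{tqft}

Let $\lambda$ be a color with $|\lambda|=n$, and put $\kappa=2\sum_i(i-1)\lambda_i$. Let $L_\lambda\subset(\Q^N)^{\otimes n}$ be the space of highest weight vectors of weight $\lambda$. It is the Specht module of $S_n$, and it carries a positive definite invariant form.

We use the following results of Mukhin, Tarasov and Varchenko. The Bethe algebra $\cB\subset U(\mf{gl}_N[z])$ is commutative and graded. It acts on $\Q[x_1,\dots,x_n]\otimes L_\lambda$ by operators that commute with the $x_i$ and with the diagonal action of $S_n$, and these operators include all symmetric polynomials \cite[Section 2]{MTV2}. They are self-adjoint for the form on $L_\lambda$ \cite{MTV1}. The module of invariants $(\Q[x_1,\dots,x_n]\otimes L_\lambda)^{S_n}$ is cyclic over $\cB$, generated by a vector of the lowest degree $\kappa$ \cite[Section 5]{MTV2}. These results are stated over $\mathbb C$, but all the objects are defined over $\Q$.

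Choose $0\ne\xi\in L_\lambda$. Let $e\in\Q[S_n]$ act on $L_\lambda$ as the orthogonal projection to $\Q\xi$, and by zero on the other simple modules. It is a primitive idempotent, and $e^\dagger=e$. Set
\[
\cA_\lambda=eM .
\]

\begin{prop}\label{frob}
$\cA_\lambda$ has a commutative, associative, $\Lambda$-bilinear product $*$ of degree $-\kappa$, with a unit $1_\lambda$ of degree $\kappa$, such that $(u*v,w)=(u,v*w)$.
\end{prop}

\begin{proof}
Contraction with $\xi$ is an isomorphism $(M\otimes L_\lambda)^{S_n}\to eM$. By Schur's lemma it preserves the forms up to a nonzero constant. The source is a quotient of the $R\otimes\cB$-module $(P\otimes L_\lambda)^{S_n}$. So $eM$ is a cyclic module over the commutative ring $R\otimes\cB$, which acts by self-adjoint operators and contains $\Lambda$ in its image. Let $1_\lambda$ be the generator, and put $(\beta1_\lambda)*(\beta'1_\lambda)=\beta\beta'1_\lambda$.
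\end{proof}

\begin{theorem}\label{z}
There are elements $z_\Sigma\in Z(\Sigma)$ of degree $\kappa\chi(\Sigma)$, for all compact oriented surfaces, which are preserved by orientation-preserving diffeomorphisms, disjoint unions, and gluing along boundary circles. For a disc with $r$ holes,
\begin{equation}\label{zplanar}
\ev(z_\Sigma)(v_1,\dots,v_r)=ev_1*\dots*ev_r .
\end{equation}
In particular, $z_{\mathrm{disc}}=1_\lambda$ and $z_{\mathrm{annulus}}=e$.
\end{theorem}

\begin{proof}
It is enough to define $z_\Sigma$ for connected $\Sigma$. In genus zero with boundary, define it by (\ref{zplanar}) and Theorem~\ref{planar}. Since the pairing on $M$ is perfect, an element of $Z(\Sigma)$ is determined by the evaluations of the spheres obtained by filling all $r+1$ boundary circles. For $z_\Sigma$ these evaluations are
\[
(1_\lambda,\ ev_0*ev_1*\dots*ev_r).
\]
This expression is symmetric. So $z_\Sigma$ does not depend on the choice of the outer circle, and it is invariant under diffeomorphisms. Inserting one disc with holes into a hole of another composes their evaluations. By associativity and Theorem~\ref{planar}, this gluing preserves $z$.

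Now let $\Sigma$ have genus $g$ and nonempty boundary. Choose $g$ disjoint circles with connected complement, cut along them, take the element just defined, and glue it back up. Any two such systems of circles are related by a diffeomorphism which is the identity near $\partial\Sigma$. By Corollary~\ref{mcg}, the resulting element $z_\Sigma$ does not depend on the choice. It is therefore invariant under diffeomorphisms.

Consider a gluing along one circle whose result has boundary. If it joins two boundary circles of one surface, add the new circle to the system. If it joins two surfaces, take the union of their systems and use the genus zero case. Either way $z$ is preserved.

For a closed surface, define $z_\Sigma$ by removing a disc and gluing $1_\lambda$ back in. The choice of disc does not matter, since all discs are isotopic. For an arbitrary gluing, first remove a disc from every component, then glue one circle at a time, and finally put the discs back.

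The formula for the degree holds in genus zero by (\ref{zplanar}), and it is preserved by gluing.
\end{proof}

\section{Chain complex of a colored link}\label{chains}

From now on every component of a link or cobordism has its own $n$, and $Z(\Sigma)$ is the tensor product over the components of $\Sigma$.

A \emph{bead} on a diagram $D$ is a point away from the crossings, labelled by a Soergel bimodule $X$ or by a complex of them. Inserting the corresponding webs into the cable gives a complex $\br{\wt D;X}$. A bead $F_i$ is an extra crossing between two adjacent strands of the cable.

\sh{Slides}
Let $T$ be the Rouquier complex of a cabled crossing. Write $XT$ and $TX$ for this complex with a bead $X$ on one of the two cables, before and after the crossing. The complex $T$ is quasi-isomorphic to a shifted permutation bimodule, and Soergel bimodules are free on either side. So in the derived category of bimodules there is an isomorphism $XT\to TX$. It is natural in $X$, commutes with shifts, and is multiplicative for tensor products of beads.

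Let $X$ be $F_i$ or a tensor product of bimodules $B_i$. Then $XT$ and $TX$ are homotopy equivalent, see \cite{LMRSW,SW}, where slide maps are constructed explicitly. Since $T$ is invertible, maps $XT\to TY$ correspond to maps $X\to Y$, with the other cable added as parallel strands. This holds in both the homotopy category and the derived category. The two categories have the same maps of homological degree zero when $X$ and $Y$ are bimodules, and when $X=Y=F_i$. Hence the derived isomorphism lifts uniquely to a homotopy equivalence
\[
\sigma_X:XT\to TX .
\]
By uniqueness, $\sigma$ is natural and multiplicative on bimodules, and so it extends to their summands. We carry it to foams by (C), and call it the \emph{slide}.

\begin{prop}\label{slide}
Slides are natural for all maps $P\to F_i$ and $B_i\to F_i[-1]$. The slide of $F_i$ is the map which {\rm(B)} assigns to the isotopy carrying the extra crossing through $T$.
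\end{prop}

\begin{proof}
For the first claim, it suffices to know that such maps are detected in the derived category. In both categories, maps $B_i\to F_i[-1]$ are the maps from $B_i$ to the kernel of $B_i\to P$. Every chain map $P\to F_i$ comes from an endomorphism of $P$. By the triangle $B_i\to P\to F_i$, it vanishes in either category exactly when that endomorphism factors through $B_i\to P$.

The slide and the isotopy map are degree zero equivalences between complexes of braids. These complexes are invertible, so the two maps differ by a factor $c\in\Q^\times$. Let $\beta$ be the map from the trivial braid to $F_i$ induced by a half-twisted band. It is not zero: after closing up the strands it becomes the map that merges two circles. Endomorphisms of the trivial web are polynomials, so $\beta$ comes from a map of bimodule complexes $P\to F_i$, and slides commute with it. Isotopy maps commute with it by (B). On the trivial braid both kinds of maps are the identity. Hence $c=1$.
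\end{proof}

\sh{The map of a net}
We use the compression theorem \cite{RS} in its relative and parametrized forms. It says that a framed cobordism can be isotoped so that its framing points along the direction of projection, and that two such positions are joined by a path of such positions. In such a position $\Sigma$ projects to an immersed surface in $\R^2\times[0,1]$. Turning the framing by a right angle makes $\wt\Sigma$ the blackboard cable. Generically, the movie of $\Sigma$ then consists of planar isotopies, Morse moves, and Reidemeister moves of types II and III.

Let $\Gamma$ be a thin net on $\Sigma$ in general position. Here we allow edges to end on $\partial\Sigma$. The stills of the movie become diagrams with beads. Define a chain map $\Phi(\Sigma,\Gamma)$ by composing the following maps:
\begin{itemize}
\item away from the crossings, the foam determined by $\Gamma$ in the thickened surface;
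\item for a Reidemeister move, which takes place away from the beads, the map that (B) assigns to the cabled move;
\item for a bead passing through a crossing, the slide or its inverse.
\end{itemize}
This assignment respects composition and split union. The map has bidegree $(0,\deg\Gamma-(N-1)\chi(\wt\Sigma))$, and for the empty net it is the map induced by $\wt\Sigma$. The next result is proved in Section~\ref{invariance}.

\begin{theorem}\label{maps}
The homotopy class of $\Phi(\Sigma,\Gamma)$ respects the relations that define $Z(\Sigma)$. It is invariant under framed isotopies of the pair $(\Sigma,\Gamma)$ rel boundary.
\end{theorem}

\sh{Definition}
Let $D$ be a diagram of a colored link $L$. By Theorem~\ref{maps}, nets on $L\times[0,1]$ give commuting actions of the algebras $\HH$ on $\br{\wt D}$, one for each component. Let $C(L)$ be the image of the product of the idempotents $e$ given by the colors. It exists because the bounded homotopy category of finitely generated free graded $R$-modules is idempotent complete. For a colored cobordism set
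\[
C(\Sigma)=\Phi(\Sigma,z_\Sigma),
\]
using on each component the element of Theorem~\ref{z} for its color. Let $\cH_R(L)$ be the homology of $C(L)$, and let $\cH(L)$ be the homology of its specialization at $t_1=\dots=t_N=0$.

\begin{proof}[Proof of Theorem~\ref{main}]
Gluing on an annulus does not change $z_\Sigma$, so $C(\Sigma)$ is a map between the images of the idempotents. The identity cobordism gives $e$, which is the identity of $C(L)$. Composition is preserved because the $z_\Sigma$ glue. Isotopy invariance follows from Theorem~\ref{maps} and the invariance of $z_\Sigma$ under diffeomorphisms. So $C$ is a functor, and so are $\cH_R$ and $\cH$. The space $\cH(L)$ is finite-dimensional, being a summand of the Khovanov--Rozansky homology of the cable.

Property (2) follows from the construction, since $n(N-1)-\kappa=\ell_\lambda$. For $\lambda=(1)$ we take $1_\lambda=1$, and then $z_\Sigma$ is the empty net. This gives (4).

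For the unknot, $C(L)$ is $\cA_\lambda$, shifted down by $n(N-1)$. By Theorem~\ref{z}, the pair of pants induces $*$ and the two discs induce $1_\lambda$ and $(1_\lambda,-)$. The module $eM$ is the Schur functor of shape $\lambda$ applied to $R[x]/p(x)$. Its shifted graded rank is therefore $s_\lambda(q^{1-N},q^{3-N},\dots,q^{N-1})=\dim_qV_\lambda$. For $\lambda=(1^k)$, it is generated over $\Lambda$ by the Vandermonde determinant. So $\cA_\lambda$ is the quotient of $\Lambda$ by the annihilator of that element. At $t=0$ this quotient kills exactly the Schur polynomials with more than $N-k$ columns, and it is $H^*(\mathrm{Gr}(k,N);\Q)$. This gives (3).

It remains to prove (1). Put a bead $B_a=P\otimes_{P^a}P$ on a component of $D$. That circle now consists of an arc labelled $a$ and a thin arc. Cut the thin strip in its identity net. This writes the identity as $\sum u_iw_i$, where $w_i$ leads to the circle labelled $a$ throughout, $u_i$ leads back, and $w_iu_j=\partial_a(y_i^*y_j)=\delta_{ij}$. By (\ref{annuli}), the nets $u'_i=u_i\rho_a$ and $w_i'=\iota_aw_i/|S_a|$ satisfy
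\[
\sum_iu'_iw'_i=1,\qquad w'_iu'_j=\delta_{ij}e_a .
\]
By Proposition~\ref{thin} and Theorem~\ref{maps}, $\br{\wt D;B_a}$ is a sum of shifted copies of $e_a\br{\wt D}$, with shifts that depend only on $a$.

The class of $B_a$ in the Hecke algebra acts as $\prod_j[a_j]!$ times the projector to $\ext^aV=\bigotimes_j\ext^{a_j}V$. If $\ext^aV\ne0$, the case of the unknot shows that the shifts add up to $\prod_j[a_j]!$. Hence the Euler characteristic of $e_a\br{\wt D}$ is the invariant with color $\ext^aV$. If $\ext^aV=0$, both are zero. The argument applies to all components at once. Finally, one matrix of Kostka numbers describes both the decomposition of the $e_a$ into primitive idempotents and the decomposition of the $\ext^aV$ into Schur functors of $V$. That matrix is invertible, and (1) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lasagna}]
By \cite[Theorem 2.1]{MWW2}, it suffices that the functor be lax monoidal, and that the sweep-around move and the full rotation of $\R^3$ act trivially. Lax monoidality holds because $C$ takes split unions to tensor products. The trace of an isotopy is a union of annuli, so it acts on $C(L)$ by the restriction of the map of the cabled isotopy. The cables of the two isotopies in question act trivially, by \cite{MWW1} and \cite[Theorem 2.2]{MWW2}.
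\end{proof}

\section{Invariance under isotopies}\label{invariance}

\subsection{Moving beads}

\begin{prop}\label{beads}
Let all beads be labelled by Soergel bimodules.
\begin{enumerate}
\item Sliding a bead from one end of a strand to the other commutes with a Reidemeister move of type II or III involving that strand, for any orientations.
\item At a crossing, the slides of two beads on different strands commute.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By naturality and multiplicativity, it suffices to treat the bead $B=B_i$. Write $F=F_i$. Let $G(X)$ be the complex of the cabled tangle before the move, with a bead $X$ at the start of the strand. Let $G'(X)$ be the complex after the move, with the bead at the end. Let $\delta_X:G(X)\to G'(X)$ be the difference of the two composites.

We have $\delta_P=0$. By Proposition~\ref{slide}, for $X=F$ the two composites are induced by isotopic tangle cobordisms. So $\delta_F=0$ by (B). Moreover, $\delta$ is natural for maps $B\to P$ and $B\to F[-1]$.

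Write $x_j$ and $x'_j$ for the left and right actions on $B$, and put $\alpha=x_i-x_{i+1}$. The endomorphism $x_i'-x_{i+1}$ of $B$ factors through the multiplication map $B\to P$. The endomorphism $x_i-x_i'$ lands in the kernel of that map, so it factors through $F[-1]$. Their sum is $\alpha$. For any factorization $B\xrightarrow{f}X\xrightarrow{g}B$ with $X=P$ or $F[-1]$, we have
\[
G'(gf)\,\delta_B=G'(g)\,\delta_X\,G(f)=0 .
\]
Hence $G'(\alpha)\delta_B=0$.

The composite $B\to B\otimes B\to B$, with $p(x_i)$ placed between the two factors, is multiplication by $(p(x_i)-p(x_{i+1}))/\alpha$. So on the web of $B$ we have
\begin{equation}\label{thick}
p(x_i)=0,\qquad \frac{p(x_i)-p(x_{i+1})}{x_i-x_{i+1}}=0 .
\end{equation}
The second polynomial is congruent to $p'(x_i)$ modulo $\alpha$. Thus $\alpha$ divides the discriminant of $p$ in the endomorphism ring of the web. It follows that $\delta_B$ is $R$-torsion.

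On the other hand, $\Hom(G(B),G'(B))\cong\End(G'(B))$. Apart from orientations, the tangle in the move is a braid, and the bead sits at one end of it. Attaching the inverse braid at the other end is an equivalence of homotopy categories, and it turns $G'(B)$ into a single web. By (A), the endomorphism module is free over $R$. So $\delta_B=0$.

(2) The difference $\delta_{X,Y}$ of the two composites vanishes for $X\in\{P,F_i\}$ and $Y\in\{P,F_j\}$, by Proposition~\ref{slide} and (B). The argument above, applied to each bead in turn, shows that $\delta_{B_i,B_j}$ is $R$-torsion. It lies in a free module, so it vanishes.
\end{proof}

\subsection{Moving the net}

We begin the proof of Theorem~\ref{maps} by fixing $\Sigma$ and its movie. Let $\Xi\subset\Sigma$ be the preimage of the double point set of the immersion. Call a point of $\Xi$ special if it lies over a Reidemeister move. Regard the critical points of time on the edges of $\Gamma$ as vertices, labelled by units and counits.

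During a generic isotopy of $\Gamma$, the composite that defines $\Phi$ changes only in the following ways.
\begin{enumerate}
\item The net moves in the complement of $\Xi$. This is an isotopy of foams.
\item Two events in disjoint discs of the plane exchange their order. The maps commute, by compatibility with planar gluing.
\item An edge passes through a tangency with $\Xi$. This inserts or removes a slide followed by its inverse.
\item A vertex crosses $\Xi$. The map is unchanged, because slides are natural and multiplicative.
\item An edge crosses a special point. After composing with slides, which are invertible, the required equality is Proposition~\ref{beads}(1).
\item Two edges on different sheets cross $\Xi$ over the same double point. This is Proposition~\ref{beads}(2).
\end{enumerate}
So $\Phi(\Sigma,\Gamma)$ depends only on the isotopy class of $\Gamma$ in $\Sigma$. A disc that carries a local relation, or a polynomial $p(x_i)$, can now be shrunk and moved off $\Xi$. There the relation holds by (A) and (C).

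\subsection{Moving the surface}

By the compression theorem, we need only consider paths of surfaces that project to immersions. Along a generic such path, the movie changes by level-preserving isotopies, by exchanges of distant events, and by the Carter--Saito moves \cite{CS} that involve no branch points. The first two kinds of change preserve $\Phi$, if the net is carried along.

Each Carter--Saito move takes place in a ball that meets $\Sigma$ in a union of disjoint discs. By the previous subsection, we may first push $\Gamma$ off these discs. Inside the ball, the two movies then give the maps of two isotopic cabled tangle cobordisms, and these agree by (B). Outside the ball the movies coincide. This completes the proof of Theorem~\ref{maps}. \qed

\section{Examples and genus bounds}\label{last}

\sh{Symmetric powers}
For $\lambda=(n)$ we have $\cA_\lambda=M^{S_n}$, with its ordinary product. When $N=2$ and $t=0$, this is $\Q[X]/X^{n+1}$, where $X=x_1+\dots+x_n$.

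\sh{The adjoint representation of $\mf{sl}(3)$}
Let $N=3$, $\lambda=(2,1)$ and $t=0$. The Specht module is spanned by vectors $l_1,l_2,l_3$ with sum zero. Put $v_k=\sum x_i^kl_i$, so that $v_1$ is the unit, and let $\mathsf e_k$ be the elementary symmetric polynomials. The Bethe algebra acts through these polynomials and the operator $y=x_1s_{23}+x_2s_{13}+x_3s_{12}$, in which the transpositions act on the Specht module only. One has
\[
yv_1=3v_2-2\mathsf e_1v_1,\qquad y^2=\mathsf e_1^2-3\mathsf e_2 .
\]
Impose $v_3=v_4=v_5=0$, and put $X=\mathsf e_1$ and $Y=\mathsf e_1+2y$. The homology of the unknot becomes the $8$-dimensional algebra
\[
\Q[X,Y]/(3X^2+Y^2,\ X^3Y),
\]
compare \cite{Ha}. In the basis $X^2,XY$ of the middle degree, the Frobenius form is proportional to $\mathrm{diag}(1,-3)$. Its determinant is not plus or minus a square, so the algebra has no graded unimodular lattice.

\sh{Generic parameters}
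We recall Gornik's theorem \cite{Go}, in the functorial form of \cite[Theorem C]{MWW2}. After tensoring with $K$, uncolored homology has a basis indexed by the labellings of the components by $1,\dots,N$. A dot on a component labelled $j$ acts by $t_j$. A cobordism in which every component joins one incoming circle to one outgoing circle induces an isomorphism.

\begin{proof}[Proof of Proposition~\ref{nonvanishing}]
Over $K$, the homology of the cable of $J$ has a basis $v_c$ indexed by words, with $x_iv_c=t_{c_i}v_c$. Suppose that $c_i=c_{i+1}$. The second polynomial in (\ref{thick}) then acts on $v_c$ by $p'(t_{c_i})\neq0$, while its product with the circle $1-s_i$ acts by zero. So $s_iv_c=v_c$. It follows that this homology is isomorphic to $\bigoplus M_\mu$ as an $\HH$-module, which gives the first claim. The modules $M_\mu$ are absolutely simple and pairwise non-isomorphic. So $\HH\otimes K$ maps onto $\mathcal E=\bigoplus\End(M_\mu)$.

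Let $\Sigma$ be a connected cobordism of genus $g$ between knots. Then $\Phi(\Sigma,-)$ is a map of $\HH$-bimodules $Z(\Sigma)\otimes K\to\mathcal E$. Its image is an ideal, and it contains the value on the empty net, which is invertible. So the map is onto. By Proposition~\ref{span}, its source has dimension at most $\sum_ad_a^2\operatorname{rk}E_a=\dim\mathcal E$. So it is an isomorphism.

The same holds for an unknotted embedding of $\Sigma$ between two unknots. The two isomorphisms differ by a bimodule automorphism of $\mathcal E$, that is, by a central unit. For the unknotted embedding, $z_\Sigma$ acts on $\cA_\lambda\otimes K$ by the $g$-th power of the handle element. It therefore suffices to show that this algebra is semisimple.

The algebra is the product of the spaces $eM_\mu$. By (\ref{trace}), the form on $M_\mu$ is a nonzero multiple of a sum of squares. It is anisotropic, because $K$ can be ordered. If $u\in eM_\mu$ and $u*u=0$, then $(u,u)=(1_\lambda,u*u)=0$, so $u=0$. Thus the algebra has no nonzero nilpotents.
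\end{proof}

Let $\mu$ be a weight of $V_\lambda$, and give $J$ the zero framing. Define $s_{\lambda,\mu}(J)$ as the least $q$-degree of a homogeneous class in $\cH_R(J)$ whose image over $K$ is a nonzero vector in the summand $eM_\mu$. Such classes exist, because homogeneous elements of $\Lambda$ separate the summands. The minimum is finite, because $\cH_R(J)$ is finitely generated.

A connected oriented cobordism of genus $g$ from $J_0$ to $J_1$ admits a framing that extends the zero framings. Its map is $\Lambda$-linear and has degree $2g\ell_\lambda$. Applying Proposition~\ref{nonvanishing} in both directions gives
\[
|s_{\lambda,\mu}(J_0)-s_{\lambda,\mu}(J_1)|\le2g\,\ell_\lambda .
\]
So each $s_{\lambda,\mu}$ is a concordance invariant, and for a nontrivial color it bounds the slice genus from below.

\end{document}
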